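\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\can}{can}
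\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\DR}{DR}

\begin{document}

\title{Holonomicity implies Theorems A and B in rigid analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete non-archimedean field of characteristic zero and $X$ a smooth quasi-compact rigid $K$-space of dimension $n$. We prove that every holonomic $\D_X$-module has a global good filtration. When $X$ is affinoid, Kiehl's Theorems A and B therefore hold for holonomic modules. Both fail in every larger dimension: for $n<d\le 2n$, we construct a coherent $\D_X$-module of dimension $d$ with $H^0=0$ and $H^1$ of infinite dimension. We also deduce that holonomic modules are stable under proper direct images and satisfy GAGA.
\end{abstract}

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
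Sur un espace rigide lisse et quasi-compact de caractéristique nulle, tout $\D$-module holonome possède une bonne filtration globale. Dans le cas affinoïde, les théorèmes A et B de Kiehl valent donc pour les modules holonomes. Nous montrons qu'ils sont faux pour les modules cohérents de toute dimension supérieure. Nous obtenons aussi la stabilité de l'holonomie par image directe propre et un théorème GAGA.
\end{abstract}

\tableofcontents

\section*{Introduction}

This paper concerns modules over differential operators of finite order in rigid analytic geometry. Let $K$ be a complete non-archimedean field of characteristic zero, $X$ a smooth affinoid $K$-space of dimension $n$, and $\D_X$ the sheaf of these operators. By the theorems of Tate and Kiehl \cite{Ki1}, a coherent $\O_X$-module is the sheaf associated with a finitely generated $\O(X)$-module (Theorem A) and has no higher cohomology (Theorem B). Mebkhout and Narváez-Macarro \cite{MN} developed the dimension theory of the ring $\D(X)$ and its Bernstein--Sato polynomials. One thus has two notions of coherent, or holonomic, module on $X$, one over the ring $\D(X)$ and one over the sheaf $\D_X$. To say that they agree is to say that Kiehl's theorem extends to $\D_X$-modules.

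For completed sheaves of operators, Theorems A and B are known. They are due to Berthelot for arithmetic $\D$-modules \cite{Be} and to Ardakov and Wadsley for coadmissible modules \cite{AW}. Kiehl's method factors a gluing matrix by successive approximations, which do not keep the order of the operators bounded. For $\D_X$ itself the question has remained open, as Reichardt records in \cite{Re}. R\k{a}czka \cite{Ra} likewise has to single out the globally finitely presented modules among the holonomic ones.

We answer this question. It has a negative answer for coherent modules, on every smooth affinoid of positive dimension. For each $d$ with $n<d\le 2n$, there is a coherent $\D_X$-module whose characteristic variety has dimension $d$, which has no nonzero global section, and whose $H^1$ has infinite dimension (see \ref{counter}). For $d=2n$ it can be taken locally free of rank two when $X$ is connected. By Bernstein's inequality, the only remaining case is the holonomic one, and there the answer is positive. More generally, our main result is that a holonomic module on a smooth quasi-compact rigid space has a global good filtration (see \ref{main}). No hypothesis is made on the residue field, the value group, or the singularities of the module.

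The closest earlier result is Malgrange's theorem on global good filtrations of holonomic modules over complex manifolds \cite{Ma1,Ma2}. It has no compactness hypothesis, whereas we treat only quasi-compact spaces. From it we take the idea of using the canonical lattice of a meromorphic connection, which goes back to Deligne \cite{De} in the regular case. Kedlaya \cite{Ke} has constructed this lattice on excellent schemes. We apply it on the normalization of the support of the module, so that resolution of singularities is not needed. On the negative side, Deligne found a complex meromorphic bundle with no global lattice (see \cite{Ma1,Ma2}). Gabber found a quasi-coherent sheaf on the rigid disc that violates Theorems A and B (see \cite[\S2.1]{Co}).

We end with two applications. Holonomicity is preserved by proper direct images (see \ref{direct}). In particular, holonomic modules on smooth proper rigid spaces have finite-dimensional de Rham cohomology, which was known over discretely valued fields of residue characteristic zero \cite{Ra}. Moreover, every analytic holonomic module on a smooth proper algebraic variety is algebraic (see \ref{gaga}).

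\medskip

The text has three chapters. In the first, we relate Theorems A and B to good filtrations and construct the counterexamples.

In the second, we give the construction of the Deligne--Malgrange lattice in the form we need. The method is classical. We give full proofs because the lattice must commute with restriction to affinoid subdomains, which is not a ring map of finite type.

In the third, after some complements on holonomic modules, we show that every nonzero holonomic module contains a nonzero coherent $\O_X$-submodule. The main result and its applications follow.

\section*{Notations}

Let $K$ be a field of characteristic zero, complete for a nontrivial non-archimedean absolute value, and fix $\pi\in K$ with $0<|\pi|<1$. Rigid spaces are taken in the sense of Tate and are quasi-separated. Smooth spaces are equidimensional. Modules are left modules unless we say otherwise.

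For an affinoid algebra $A$, let $\Omega_A$ be the finite module of differentials and $T_A$ its dual. We use the following standard facts freely (see \cite{BGR} for the foundations). Affinoid algebras are Jacobson and excellent. The map $A\to A'$ to the algebra of an affinoid subdomain is flat and induces isomorphisms on completed local rings at the points of $\Sp A'$. It preserves reducedness, normality and pure dimension, and $\Omega_{A'}=A'\otimes_A\Omega_A$.

Suppose that $A$ has pure dimension $n$ and is regular at a prime $\p$ of height $c$. Then there are $f\notin\p$ and $x_1,\dots,x_n\in A$ such that $\p A_f=(x_1,\dots,x_c)$ and the $dx_i$ form a basis of $(\Omega_A)_f$. Indeed, take suitable regular parameters at a closed point where both $A$ and $A/\p$ are regular. We call the $x_i$ \emph{coordinates along $\p$}. The dual derivations commute.

\section{Coherent $\D$-modules and global sections}

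Throughout this chapter, $X$ is a smooth rigid space of dimension $n$.

\subsection{Preliminaries: good modules}

\begin{para}\label{tilde}
Let $U=\Sp A$ be affinoid. An $A$-module $M$, finitely generated or not, defines a sheaf $\widetilde M$ with $\widetilde M(U')=\O(U')\otimes_AM$ on affinoid subdomains. By Tate's acyclicity theorem \cite[\S8.2]{BGR}, $H^i(U,\widetilde M)=0$ for $i>0$. The functor $M\mapsto\widetilde M$ is exact, fully faithful, and commutes with inductive limits.

If $U$ is open in $X$, the ring $\D(U)$ has the filtration $F_k$ by order, with graded ring $\Sym_AT_A$. It is noetherian, and $\D(U')=\O(U')\otimes_A\D(U)$. We say that $U$ is \emph{adapted} to a $\D_X$-module $\M$ if $\M|U\simeq\widetilde M$ for a finitely generated $\D(U)$-module $M$. The module $\M$ is \emph{coherent} if $X$ has an admissible covering by adapted affinoids. Theorem A for $\M$ is the assertion that every open affinoid is adapted, and it implies Theorem B.

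The \emph{dimension} of $M$ is the Krull dimension of $\gr M$ for a good filtration. It can be computed on completed local rings at closed points. It is therefore local on $U$, and defines the dimension of a coherent $\D_X$-module.

Let $\FF$ be a coherent $\O_X$-module and $\M$ a coherent $\D_X$-module. On an adapted affinoid, any $\O_X$-linear map $\FF\to\M$ comes from a map of modules. Hence its kernel and image are $\O_X$-coherent, and its image generates a coherent $\D_X$-submodule.
\end{para}

\begin{defi}
A coherent $\D_X$-module $\M$ is \emph{good} if it is generated by a coherent $\O_X$-submodule $\N$. Equivalently, it has a global good filtration, for instance $F_k\M=F_k\D_X\cdot\N$.
\end{defi}

\begin{lemm}\label{good-affinoid}
If $X$ is affinoid, a coherent $\D_X$-module $\M$ is good if and only if $X$ is adapted to $\M$.
\end{lemm}

\begin{proof}
Suppose that $\M$ is generated by a coherent $\O_X$-submodule $\N$. By Kiehl's theorem, $F_k\M$ is associated with $F_k\D(X)\cdot\N(X)$. Passing to the limit, $\M$ is associated with $\D(X)\cdot\N(X)$. The converse is clear.
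\end{proof}

\begin{lemm}\label{serre}
Suppose that $X$ is quasi-compact, and let $0\to\M'\to\M\to\M''\to0$ be an exact sequence of coherent $\D_X$-modules. Then $\M$ is good if and only if $\M'$ and $\M''$ are good.
\end{lemm}

\begin{proof}
Choose a finite covering by affinoids $U_i$ adapted to the three modules. If $\M$ is good, so is $\M''$. The sheaves $\M'\cap F_k\M=\ker(F_k\M\to\M'')$ are $\O_X$-coherent. For large $k$ they contain generators of every $\M'(U_i)$, so $\M'$ is good.

Conversely, let $F_k\M'$ be a good filtration and $\N''$ a coherent $\O_X$-submodule generating $\M''$. Lifting generators of $\N''(U_i)$ gives a coherent $\O_{U_i}$-submodule $\N_i\subset\M|U_i$ with image $\N''|U_i$. Cover each $U_i\cap U_j$ by finitely many affinoids $V$. On each of them, $\N_i(V)\subset\N_j(V)+\M'(V)$. As $\N_i(V)$ is finitely generated, we get $\N_i(V)\subset\N_j(V)+F_k\M'(V)$ for all $i,j,V$ once $k$ is large. The sheaves $\N_i+F_k\M'|U_i$ then glue to a coherent $\O_X$-submodule, which generates $\M$ for large $k$.
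\end{proof}

\subsection{Failure of Theorems A and B for coherent modules}

\begin{lemm}\label{series}
Let $R_0=K\langle y_1,\dots,y_e\rangle$ with $e\ge1$, and put $z=y_1/\pi$. Let $U_0,V_0,W_0\subset\Sp R_0$ be defined by $|z|\le1$, $|z|\ge1$ and $|z|=1$ respectively. Set
$$u=\sum_{k\ge1}\pi^k\bigl(z^{k^2}+z^{-k^2}\bigr)\in\O(W_0).$$
Let $S$ be a finitely generated torsion-free $R_0$-module. Let $a,b$ be two sections of $\widetilde S$, both on $U_0$ or both on $V_0$. If $ua=b$ on $W_0$, then $a=b=0$. In particular, restriction from $U_0$ or $V_0$ to $W_0$ is injective.
\end{lemm}

\begin{proof}
Embedding $S$ in a finite free module, we reduce by flatness to $S=R_0$. Expanding in $y_2,\dots,y_e$, we reduce to $e=1$.

Suppose that $a\ne0$. The rings $\O(U_0)$ and $\O(V_0)$ are affinoid domains of dimension one, so the quotient by $a$ has finite dimension over $K$. Hence $a$ divides a monic polynomial $P(z)$, of degree $l$ say. Then $Pu$ extends to the disc $|z|\le1$, or to the annulus $1\le|z|\le|\pi|^{-1}$. For large $k$, the coefficients of $z^{l-k^2}$ and $z^{l+k^2}$ in $Pu$ both equal $\pi^k$. The former exclude the disc and the latter exclude the annulus. Thus $a=0$, and then all Laurent coefficients of $b$ vanish.
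\end{proof}

\begin{theo}\label{counter}
Suppose that $X=\Sp A$ is affinoid. Let $I\subset A$ be a prime ideal with $e=\dim A/I\ge1$. There is a coherent $\D_X$-module $\M$ of dimension $n+e$, locally isomorphic to $(\D_X/\D_XI)^2$, such that
$$H^0(X,\M)=0,\qquad\dim_KH^1(X,\M)=\infty.$$
In particular, Theorems A and B fail in every dimension $d$ with $n<d\le2n$.
\end{theo}

\begin{proof}
{\it Step $1)$: construction of $\M$.}
Put $B=A/I$ and choose a finite injection $R_0=K\langle y_1,\dots,y_e\rangle\to B$. Lift $y_1$ to $x\in A$. Let $U,V,W\subset X$ be defined by $|x|\le|\pi|$, $|x|\ge|\pi|$ and $|x|=|\pi|$. The series of \ref{series}, with $z=x/\pi$, defines $u\in\O(W)$.

Since $\Omega_B$ has generic rank $e$, we have $T_B\neq0$. Since $\Omega_A$ is projective, a nonzero element of $T_B$ lifts to some $\partial\in T_A$. Thus $\partial(I)\subset I$ and $\partial\notin IT_A$.

Put $\PP=\D_X/\D_XI$. Right multiplication by $\partial$, or by a function, preserves $\D_XI$ and so acts $\D_X$-linearly on $\PP$. Define an endomorphism $\gamma$ of $\PP^2|W$ by
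$$\gamma(p_1,p_2)=(p_1+r\partial,\ p_2+r\partial u),\qquad\text{where } r=p_1u-p_2.$$
Here $\partial u$ is a product of operators. The quantity $r$ is unchanged by $\gamma$. Hence $\gamma$ is invertible, with inverse obtained by replacing $\partial$ with $-\partial$. Let $\M$ be the module obtained by gluing $\PP^2|U$ to $\PP^2|V$ along $\gamma$.

As $\gr\D(X)$ is flat over $A$, the order filtration on $\PP(X)=\D(X)\otimes_AB$ has graded pieces
$$S_k=\Sym^k_B(T_A/IT_A).$$
So $\M$ has dimension $n+e$. Each $S_k$ is a nonzero finite projective $B$-module, hence is finite and torsion-free over $R_0$. Its sections on $U,V,W$ are those of this $R_0$-module on $U_0,V_0,W_0$. Thus \ref{series} applies to $S_k$. In particular, restricting a section of $\PP$ from $U$ or $V$ to $W$ preserves its order.

\medskip
{\it Step $2)$: $H^0(X,\M)=0$.}
A global section is a pair $p\in\PP(U)^2$, $p'\in\PP(V)^2$ with $p'=\gamma(p)$ on $W$. If $p=0$, then $p'=0$. Otherwise, let $k$ be the order of $p$ and $(a_1,a_2)\ne0$ its symbol. By \ref{series}, the element $\sigma=ua_1-a_2$ of $\widetilde S_k(W)$ is nonzero.

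Let $\xi\in S_1$ be the symbol of $\partial$. It is a nonzero element of the domain $\bigoplus_k S_k$. By flatness, multiplication by $\xi$ remains injective over $W$. Hence $p'$ has order $k+1$, and its symbol $(b_1,b_2)\in\widetilde S_{k+1}(V)^2$ restricts to $(\sigma\xi,\sigma\xi u)\neq0$. This gives $ub_1=b_2$ on $W$, which contradicts \ref{series}.

\medskip
{\it Step $3)$: $H^1(X,\M)$ has infinite dimension.}
Left multiplication by $x$ is injective on each $\widetilde S_k$, hence on $\M$. By Step $2)$, $H^0(X,\M/x\M)$ embeds in $H^1(X,\M)$. Since $x$ is invertible on $V$, we have $H^0(X,\M/x\M)=(\PP(U)/x\PP(U))^2$. This space has a filtration with graded pieces $(S_k/y_1S_k)^2$ for $k\ge0$. They are all nonzero, because $B/y_1B\ne0$.
\end{proof}

\section{Canonical lattices and restriction to affinoid subdomains}

\subsection{The case of a complete discrete valuation ring}

\begin{para}\label{euler}
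Fix a $\Q$-linear map $w\colon K\to\Q$ with $w(1)=1$. If $\lambda$ is algebraic over $K$, let $w(\lambda)$ be the value of $w$ on the average of the conjugates of $\lambda$. Then $w(a\lambda+b)=aw(\lambda)+b$ for $a,b\in\Q$.

In this subsection, $O$ is a complete discrete valuation ring containing the field $K$, with maximal ideal $\m$, fraction field $F$ and normalized valuation $v$. A $K$-derivation $\theta$ of $F$ is an \emph{Euler derivation} if
$$\theta(a)/a\in v(a)+\m\qquad\text{for all }a\in F^\times.$$
Equivalently, $\theta(O)\subset\m$ and $\theta(t)\equiv t\bmod\m^2$ for one uniformizer $t$.

Let $F'/F$ be finite, of ramification index $e$. Then $\theta$ extends uniquely to $F'$, and $e\theta$ is an Euler derivation of $F'$. For an unramified extension, this follows by differentiating the minimal polynomial of a generator of the ring of integers. As the residue characteristic is zero, the only other case to consider is $F'=F(s)$ with $s^e=t$, where it is immediate.
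\end{para}

\begin{defi}\label{decomposed}
Let $\theta$ be an Euler derivation. Let $V$ be a finite-dimensional $F$-vector space with an additive operator $\nabla_\theta$ satisfying the Leibniz rule for $\theta$, and let $J\subset\Q$ be an interval.
\begin{itemize}
\item A lattice $L\subset V$ is \emph{decomposed with weights in $J$} if there are a decomposition $L=\bigoplus_iL_i$ and elements $q_i\in F$ with the following property. The operator $\nabla_\theta-\theta(q_i)$ preserves $L_i$, and its eigenvalues $\lambda$ on $L_i/\m L_i$ are algebraic over $K$ and satisfy $w(\lambda)\in J$.
\item A \emph{$\theta$-splitting} of $V$ consists of a finite extension $F'/F$, of ramification index $e$, and a lattice $L'\subset F'\otimes_FV$ that is decomposed for $e\theta$ with weights in $[0,1)$.
\end{itemize}
Multiplying a decomposed lattice by $\m^k$ adds $k$ to its weights. A finite extension of ramification index $e$ multiplies them by $e$.
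\end{defi}

\begin{lemm}\label{compare}
If $L$ is decomposed with weights $\ge a$, and $L'\subset V$ is decomposed with weights $<a+1$, then $L\subset L'$.
\end{lemm}

\begin{proof}
Choose bases of a summand of $L$ and of a summand of $L'$. In these bases $\nabla_\theta$ has matrices $\theta(q)+H$ and $\theta(q')+H'$, with $H,H'$ integral. The projection of the span of the first summand to the span of the second commutes with $\nabla_\theta$. Its matrix $G$ therefore satisfies
$$\theta(G)+\theta(q'-q)G+H'G-GH=0.$$
We must show that $G$ is integral. Suppose that $G=t^jG_0$, with $G_0$ integral and nonzero modulo $\m$.

If $q'-q\notin O$, then $\theta(q'-q)$ has negative valuation. The second term of the equation then has smaller valuation than all the others, which is impossible. Hence $\theta(q'-q)\in\m$, and $(j+H')G_0\equiv G_0H\bmod\m$. It follows that $j+\lambda'=\lambda$ for some eigenvalues $\lambda,\lambda'$ of $H,H'$ modulo $\m$. Thus $j=w(\lambda)-w(\lambda')>-1$.
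\end{proof}

\begin{lemm}\label{can}
Suppose that $V$ has a $\theta$-splitting $(F',L')$.
\begin{enumerate}
\item The $O$-lattice $\can_\theta(V)=V\cap L'$ does not depend on the splitting.
\item Let $O\subset O_1$ be an extension of complete discrete valuation rings, not necessarily finite, such that $\m O_1$ is the maximal ideal. Suppose that $\theta$ extends to an Euler derivation of the fraction field $F_1$. Then $V_1=F_1\otimes_FV$ has a $\theta$-splitting, and $\can_\theta(V_1)=O_1\otimes_O\can_\theta(V)$.
\item If $L\subset V$ is a lattice with $\nabla_\theta L\subset\m L$, then $\can_\theta(V)=L$.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Let $(F'',L'')$ be another splitting. Choose a finite extension containing $F'$ and $F''$, with ring of integers $O^*$, uniformizer $\varpi$, and ramification index $e$ over $F''$. The lattice $\varpi^{e-1}O^*L'$ has weights $\ge e-1$, and $O^*L''$ has weights $<e$. By \ref{compare}, the first is contained in the second.

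The coordinates of an element of $V\cap L'$ in a basis of $L''$ thus have $\varpi$-adic valuation $>-e$. They lie in $F''$, so they are integral. Hence $V\cap L'\subset V\cap L''$, and we conclude by symmetry.

2. Let $O'$ be the ring of integers of $F'$ and $s$ a uniformizer. The ring $O'\otimes_OO_1$ is finite and flat over $O_1$. Modulo $s$ it is a tensor product of fields of characteristic zero, hence reduced. It is therefore a finite product of discrete valuation rings $O'_k$, each with uniformizer $s$. Every lattice $O'_k\otimes_{O'}L'$ gives a $\theta$-splitting of $V_1$. By flatness and the first assertion,
$$O_1\otimes_O(V\cap L')=V_1\cap\prod_k(O'_k\otimes_{O'}L')=\can_\theta(V_1).$$

3. The pair $(F,L)$ is a splitting, with a single summand and $q=0$.
\end{proof}

\begin{prop}\label{exist}
Let $O=\kappa[[t]]$, where $\kappa$ is a field containing $K$. Let $\delta_2,\dots,\delta_m$ be $\kappa$-linearly independent $K$-derivations of $\kappa$ whose common kernel is algebraic over $K$, and let them act on $F$ coefficientwise. Let $V$ be a finite-dimensional $F$-vector space with commuting Leibniz operators $\nabla_{\partial_t},\nabla_{\delta_2},\dots,\nabla_{\delta_m}$. Extend $\xi\mapsto\nabla_\xi$ linearly to the $F$-span $\mathfrak T$ of $\partial_t,\delta_2,\dots,\delta_m$.

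Then one pair $(F',L')$ is a $\theta$-splitting of $V$ for all Euler derivations $\theta\in\mathfrak T$. In particular, $\can(V)=\can_\theta(V)$ does not depend on $\theta\in\mathfrak T$.
\end{prop}

\begin{proof}
{\it Step $1)$: formal decomposition.}
The Levelt--Turrittin theorem \cite{Le} provides a finite extension $F'=\kappa'((s))$, with $s^e=t$, and a decomposition $F'\otimes_FV=\bigoplus V_i$ of the following kind. Put $\theta_0=s\partial_s$. Each $V_i$ has a basis in which $\nabla_{\theta_0}$ has matrix $\theta_0(q_i)+C_i$, where the $q_i\in s^{-1}\kappa'[s^{-1}]$ are distinct and $C_i$ has entries in $\kappa'$.

Enlarge $\kappa'$ so that it contains the eigenvalues of the $C_i$. Multiplying a basis of a generalized eigenspace by $s^k$ adds $k$ to its eigenvalue. We may thus assume that no two eigenvalues of the same $C_i$ differ by a nonzero integer.

\medskip
{\it Step $2)$: the other derivations.}
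Let $\delta$ be one of the $\delta_j$, extended to $F'$. Let $H$ and $\Delta$ be the matrices of $\nabla_{\theta_0}$ and $\nabla_\delta$. Since these operators commute,
$$\theta_0(\Delta)+[H,\Delta]=\delta(H).$$
For $i\ne i'$, the corresponding block of this equation is
$$\theta_0(\Delta_{ii'})+\theta_0(q_i-q_{i'})\Delta_{ii'}+C_i\Delta_{ii'}-\Delta_{ii'}C_{i'}=0.$$
Comparing valuations gives $\Delta_{ii'}=0$.

Write $\Delta_{ii}=\delta(q_i)+\sum_kG_ks^k$, with $G_k$ over $\kappa'$. For $k\ne0$ we get $kG_k+[C_i,G_k]=0$, so $G_k=0$ by the assumption on the eigenvalues. For $k=0$ we get $\delta(C_i)=[C_i,G_0]$. Thus $\delta$ kills the traces of all powers of $C_i$, and hence the eigenvalues of $C_i$.

An element of $\kappa'$ killed by all the $\delta_j$ is algebraic over $K$, as one sees by differentiating its minimal polynomial over $\kappa$. The eigenvalues of the $C_i$ are therefore algebraic over $K$.

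\medskip
{\it Step $3)$: conclusion.}
Rescale the bases again, so that $w(\lambda)\in[0,1)$ for every eigenvalue $\lambda$. No two eigenvalues differ by a nonzero integer, so Step $2)$ applies to the new bases. Let $L_i\subset V_i$ be the lattices they span. Then $\nabla_\xi-\xi(q_i)$ preserves $L_i$ for $\xi=\theta_0,\delta_2,\dots,\delta_m$.

Let $\theta=b\,t\partial_t+\sum b_j\delta_j$ be an Euler derivation. Evaluating at $t$ gives $b\in1+\m$. The inclusion $\theta(\kappa)\subset\m$ and the independence of the $\delta_j$ give $b_j\in\m$. Since $e\theta=b\theta_0+\sum eb_j\delta_j$, the operator $\nabla_{e\theta}-e\theta(q_i)$ preserves $L_i$ and reduces to $C_i$. We take $L'=\bigoplus L_i$.
\end{proof}

\subsection{The case of a reduced affinoid algebra}

\begin{para}\label{generic}
Let $B$ be a reduced affinoid algebra of pure dimension $m$, with total ring of fractions $Q$ and normalization $R$. A \emph{generic connection} on $B$ is a finite $Q$-module $V$ with an action $\xi\mapsto\nabla_\xi$ of $Q\otimes_BT_B=Q\otimes_RT_R$. The action is required to be $Q$-linear in $\xi$, to satisfy the Leibniz rule, and to respect brackets.

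Let $\q\subset R$ be a prime of height one. Let $O_\q$ be the completion of $R_\q$ and $F_\q$ its fraction field. Choose coordinates $t,x_2,\dots,x_m$ along $\q$, with dual derivations $\partial_t,\delta_2,\dots,\delta_m$. These extend by continuity to $O_\q$. The Taylor map $a\mapsto\sum_k(-t)^k\partial_t^k(a)/k!$ shows that $\kappa=\ker\partial_t$ is a coefficient field. So $O_\q=\kappa[[t]]$, and the $\delta_j$ act coefficientwise.

Identify $\kappa$ with the fraction field of $R/\q$. The $\delta_j$ are then dual to the basis $dx_2,\dots,dx_m$ of $\kappa\otimes\Omega_{R/\q}$. If $g\in\kappa$ is killed by all of them, expand $g$ in power series at a smooth closed point of $\Sp(R/\q)$ where it is defined. The expansion is constant, so $g$ is algebraic over $K$.

Proposition \ref{exist} therefore gives a lattice $\can(F_\q\otimes_QV)$. It does not depend on the coordinates, because $\mathfrak T=F_\q\otimes_RT_R$ does not. We put
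$$\Lambda(V)=\{v\in V\ :\ v\in\can(F_\q\otimes_QV)\text{ for every $\q$ of height one}\}.$$
\end{para}

\begin{prop}\label{lattice}
The $B$-module $\Lambda(V)$ is finitely generated and spans $V$ over $Q$. Let $\Sp B'\subset\Sp B$ be an affinoid subdomain, $Q'$ the total ring of fractions of $B'$, and $V'=Q'\otimes_QV$ the induced generic connection. Then $\Lambda(V')=B'\otimes_B\Lambda(V)$.
\end{prop}

\begin{proof}
The ring $R'=B'\otimes_BR$ defines an affinoid subdomain of $\Sp R$, so it is normal. It is finite over $B'$ and lies between $B'$ and $Q'$. Hence it is the normalization of $B'$. We may therefore assume that $B=R$, and then that $R$ is a domain.

Let $N$ be the $R$-span of a basis of $V$. Choose $g\in R\setminus\{0\}$ with $\nabla_\xi N\subset g^{-1}N$ for all $\xi\in T_R$. If $g\notin\q$, then $\nabla_{\partial_t}$ preserves $O_\q\otimes N$. By \ref{can}.3 applied to $t\partial_t$, this is the canonical lattice at $\q$. Only finitely many primes of height one contain $g$. By the local description of reflexive lattices over a normal noetherian domain \cite[VII, \S4.3]{Bo}, $\Lambda=\Lambda(V)$ is a finite reflexive $R$-module spanning $V$, and
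$$\Lambda_g=N_g,\qquad O_\q\otimes_R\Lambda=\can(F_\q\otimes_QV)\quad\text{for all }\q.$$

By flatness, $R'\otimes_R\Lambda$ is reflexive. It suffices to check that it gives the canonical lattice at each prime $\q'\subset R'$ of height one. Again by flatness, the prime $\q$ of $R$ below $\q'$ has height at most one.

If $\q=0$, then $g\notin\q'$. The localization of $R'\otimes_R\Lambda$ at $\q'$ is $R'_{\q'}\otimes_RN$. It is stable under $T_{R'}=R'\otimes_RT_R$, and \ref{can}.3 applies.

If $\q$ has height one, a uniformizer $t$ of $R_\q$ is also one of $R'_{\q'}$, because $R'/\q R'$ is reduced. The derivation $\partial_t$ extends to an element of $(T_{R'})_{\q'}$. Thus $t\partial_t$ is an Euler derivation of both $F_\q$ and $F_{\q'}$, and by \ref{exist} it computes both canonical lattices. We conclude by \ref{can}.2.
\end{proof}

\section{Holonomicity implies Theorems A and B}

\subsection{Complements on holonomic modules}

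In this subsection, $A$ is a smooth affinoid algebra of dimension $n$ with global coordinates, that is, $\Omega_A$ has a basis of exact differentials. We put $D=\D(\Sp A)$, and $D_f=A_f\otimes_AD$ for $f\in A$. The support in $\operatorname{Spec}A$ of a finitely generated $D$-module is the support of a finite set of generators, so it is closed.

\begin{para}\label{recall}
A finitely generated module over $D$ or $D_f$ is \emph{holonomic} if its dimension is at most $n$. The same definition applies to coherent modules on a smooth space of dimension $n$. Holonomic modules are stable under submodules, quotients and extensions. We use the following results of \cite[\S1 and \S3]{MN}.
\begin{enumerate}
\item If $M$ is a holonomic $D$-module, then $M_f$ is a holonomic $D$-module.
\item The rings $D$ and $D_f$ have global dimension at most $n$. For $M$ finitely generated, $M^*=\Ext^n_D(M,D)$ is holonomic. Moreover, $M$ is holonomic if and only if $\Ext^i_D(M,D)=0$ for $i\ne n$. The same holds over $D_f$.
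\end{enumerate}
Dualizing the map $\RR\Hom_D(M,D)\to M^*[-n]$ gives a map $M^{**}\to M$. It commutes with localization and is bijective for holonomic modules. Taking its image, we obtain:
\begin{enumerate}
\item[3.] If $M$ is finitely generated and $M_f$ is holonomic over $D_f$, then $M$ has a holonomic submodule $M'$ with $M'_f=M_f$.
\end{enumerate}
\end{para}

\begin{lemm}\label{kashiwara}
Let $M$ be a finitely generated $D$-module and $\p\subset A$ a prime of height $c$. Suppose that no prime strictly contained in $\p$ lies in the support of $M$. For sufficiently divisible $f\notin\p$, the module $E=\{v\in M_f:\p v=0\}$ has the following properties.
\begin{enumerate}
\item It is free over $A_f/\p A_f$, and $(A/\p)\otimes^\LL_AM_f\simeq E[c]$.
\item It has finite rank if and only if $M_f$ is holonomic over $D_f$.
\item If $\p$ is maximal, then $M_f=D\otimes_AE$.
\end{enumerate}
\end{lemm}

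\begin{proof}
Choose $f$ so that $M_f$ is supported on $V(\p)$ and $A_f$ has coordinates $x_1,\dots,x_n$ along $\p$. Then $x_1,\dots,x_c$ act locally nilpotently on $M_f$. Kashiwara's lemma, which uses only the Weyl algebra relations (see the proof of \cite[1.6.1]{HTT}), gives
$$M_f=K[\partial_1,\dots,\partial_c]\otimes_KE.$$
This proves the third assertion. The Koszul complex of $x_1,\dots,x_c$ gives the formula in the first.

The ring $(A_f/\p A_f)[\partial_{c+1},\dots,\partial_n]$ acts on $E$. Its submodules correspond to those of $M_f$, so $E$ is finitely generated over it. A good filtration of $E$ induces one of $M_f$ with $\gr M_f=K[\xi_1,\dots,\xi_c]\otimes_K\gr E$. By generic freeness \cite[14.4]{Ei}, we may choose $f$ so that all the graded pieces of $E$ are free over $A_f/\p A_f$. Then $E$ is free. Its rank is finite exactly when $\dim\gr E\le n-c$, that is, when $\dim M_f\le n$.
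\end{proof}

The next proposition is needed only for \ref{direct}. It is the affinoid form of Bernstein's criterion \cite[3.3.1]{HTT}. Its proof passes to the quotient by the largest holonomic submodule, as Caro does for arithmetic $\D$-modules in \cite[\S3.3]{Ca}.

\begin{prop}\label{criterion}
Let $C$ be a bounded complex of $D$-modules with finitely generated cohomology. Suppose that $K(y)\otimes^\LL_AC$ has finite-dimensional cohomology for every $y\in\Sp A$. Then the modules $H^j(C)$ are holonomic.
\end{prop}

\begin{proof}
We first check that a holonomic module $M$ has finite-dimensional derived fibres. Let $g_1,\dots,g_k$ generate the ideal of $y$, and put
$$\check C_y=\bigotimes_{i=1}^k\,(A\to A_{g_i}),$$
with each factor in degrees $0$ and $1$. The complexes $M$ and $\check C_y\otimes_AM$ have the same derived fibre at $y$. By \ref{recall}.1, the cohomology modules of the second are holonomic, and they are supported at $y$. Lemma \ref{kashiwara} gives the claim.

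Let $N_j$ be the quotient of $H^j(C)$ by its largest holonomic submodule. It has no nonzero holonomic submodule. Suppose that the $N_j$ are not all zero. Let $\p$ be minimal in the union of their supports, of height $c$. Choose $f$ as in \ref{kashiwara} for all the $N_j$, and a closed point $y\in V(\p)$ with $f(y)\ne0$.

Modulo finite-dimensional spaces, $\Tor_i^A(K(y),H^j(C))$ is isomorphic to $\Tor_i^A(K(y),N_j)$, which vanishes for $i\ne c$. The spectral sequence computing $K(y)\otimes_A^\LL C$ thus degenerates modulo finite-dimensional spaces. So every $\Tor_c^A(K(y),N_j)$ has finite dimension. By \ref{kashiwara}, the $(N_j)_f$ are holonomic. By \ref{recall}.3 they vanish, which contradicts the choice of $\p$.
\end{proof}

\subsection{Proof of the main result}

Let $X$ be a smooth rigid space of dimension $n$.

\begin{lemm}\label{key}
Every nonzero holonomic $\D_X$-module $\M$ contains a nonzero coherent $\O_X$-submodule.
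\end{lemm}

\begin{proof}
Consider the affinoids $U=\Sp A$ that have global coordinates and are adapted to $\M$. For each of them we construct a finite $A$-submodule $N(U)$ of $M=\M(U)$. We check that $N(U')=A'\otimes_AN(U)$ for every affinoid subdomain $U'=\Sp A'$ of $U$, and that $N(U)\ne0$ for some $U$. The $N(U)$ then glue to the required subsheaf.

\medskip
{\it Step $1)$: the part with smallest support.}
Let $M_{\le d}$ be the set of elements of $M$ whose support has dimension at most $d$. It is a $\D(U)$-submodule. Its associated primes over $A$ have dimension $\le d$, and those of $M/M_{\le d}$ have dimension $>d$. These two properties characterize it.

For any $A$-module $G$, flatness shows that the associated primes of $A'\otimes_AG$ are those of the $A'/\p A'$, with $\p$ associated to $G$ \cite[IV, \S2.6]{Bo}. Each ring $A'/\p A'$ is zero, or reduced of pure dimension $\dim A/\p$. Hence the formation of $M_{\le d}$ commutes with restriction to $U'$.

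Let $m$ be the least integer such that $M_{\le m}\ne0$ for some $U$. For every $U$, put $P=M_{\le m}$. This is a holonomic module whose associated primes all have dimension $m$. They are thus the finitely many generic points of its support. Let $I$ be their intersection, and put
$$B=A/I,\qquad E=\{v\in P:Iv=0\}.$$
The formation of $I$, $B$ and $E$ commutes with restriction. If $P=0$, we set $N(U)=0$.

Otherwise $B$ is reduced of pure dimension $m$, and the associated primes of $E$ are the minimal primes of $B$. So $E$ is a nonzero torsion-free $B$-module. Let $Q$ be the total ring of fractions of $B$. By \ref{kashiwara}.2, applied to $P$ at each minimal prime of $I$, the $Q$-module $Q\otimes_BE$ is finite.

\medskip
{\it Step $2)$: a generic connection.}
Put $L=\bigwedge^{n-m}_B(I/I^2)$, so that $Q\otimes_BL$ is free of rank one, and set
$$V=Q\otimes_BL\otimes_BE.$$
A derivation $\xi\in T_A$ with $\xi(I)\subset I$ acts on $B$ and on $I/I^2$. It also preserves $E$, since $a\xi v=\xi av-\xi(a)v=0$ for $a\in I$ and $v\in E$. It therefore acts on $V$. This action is $A$-linear in $\xi$ and respects brackets.

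Suppose that $\xi=a\partial$, with $a\in I$ and $\partial\in T_A$. On $E$ it acts as multiplication by $-\partial(a)$. On $I/I^2$ it acts as the $B$-linear map $b\mapsto\partial(b)a$, whose trace over $Q$ is $\partial(a)$. Hence it acts as zero on $V$.

Since $\Omega_A$ is projective, $T_B$ is the quotient by $IT_A$ of the module of derivations preserving $I$. Thus $V$ is a generic connection on $B$. Derivations of $B$ extend to $B'=A'/IA'$ and generate $T_{B'}$. So the generic connection attached to $U'$ is the induced connection $V'=Q'\otimes_QV$.

\medskip
{\it Step $3)$: construction of $N(U)$.}
With the lattice $\Lambda(V)$ of \ref{generic}, put
$$N(U)=\ker\bigl(E\longrightarrow\Hom_B(L,V/\Lambda(V))\bigr),$$
where $v\in E$ is sent to the map $l\mapsto l\otimes v$.

Choose $l\in L$ generating $Q\otimes_BL$. As $E$ is torsion-free, $v\mapsto l\otimes v$ embeds $N(U)$ in $\Lambda(V)$. So $N(U)$ is finite over $B$ by \ref{lattice}. Moreover, $L$ is finite and $\Lambda(V)$ spans $V$. Hence every element of $E$, multiplied by a suitable non-zero-divisor of $B$, lies in $N(U)$. In particular, $N(U)\ne0$.

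\medskip
{\it Step $4)$: restriction.}
Since $B'$ is flat over $B$ and $L$ is finitely presented, $B'\otimes_BN(U)$ is the kernel of
$$B'\otimes_BE\longrightarrow\Hom_{B'}\bigl(B'\otimes_BL,\ B'\otimes_B(V/\Lambda(V))\bigr).$$
The map $B'\otimes_BV\to V'$ is injective, and $\Lambda(V')=B'\otimes_B\Lambda(V)$ by \ref{lattice}. Therefore $B'\otimes_B(V/\Lambda(V))$ embeds in $V'/\Lambda(V')$, and the kernel above is $N(U')$.
\end{proof}

\begin{theo}\label{main}
On a smooth quasi-compact rigid $K$-space $X$, every holonomic $\D_X$-module has a global good filtration.
\end{theo}

\begin{proof}
Let $\M$ be holonomic, and choose a finite covering by affinoids $U_i$ adapted to $\M$. By \ref{good-affinoid}, a good submodule of $\M$ is determined by its sections on the $U_i$. Since the modules $\M(U_i)$ are noetherian, $\M$ has a maximal good submodule $\M_1$.

Suppose that $\M/\M_1\neq0$. This module is holonomic, so by \ref{key} it contains a nonzero good submodule. The inverse image of that submodule in $\M$ is good by \ref{serre}. This contradicts the maximality of $\M_1$.
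\end{proof}

\begin{coro}[Theorems A and B]\label{AB}
Let $X$ be a smooth affinoid. The functors $\Gamma(X,-)$ and $\D_X\otimes_{\D(X)}-$ are quasi-inverse equivalences between holonomic $\D_X$-modules and holonomic $\D(X)$-modules. Every holonomic $\D_X$-module $\M$ satisfies $H^i(X,\M)=0$ for $i>0$.
\end{coro}

\begin{proof}
Combine \ref{main}, \ref{good-affinoid} and \ref{tilde}.
\end{proof}

\subsection{Application: proper direct images and GAGA}

\begin{para}
Let $h\colon X\to Y$ be a morphism of smooth rigid spaces. Write $\DR(\M)=\Omega_X^\bullet\otimes_{\O_X}\M\,[\dim X]$ for the de Rham complex. It represents $\omega_X\otimes^\LL_{\D_X}\M$. The direct image $h_+\M$ is obtained, by the usual change of sides, from the complex of right $\D_Y$-modules
$$\RR h_*\DR(\M\otimes_{\O_X}h^*\D_Y).$$
\end{para}

\begin{theo}\label{direct}
If $h$ is proper and $\M$ is holonomic, the cohomology sheaves of $h_+\M$ are holonomic. In particular, a holonomic module on a smooth proper rigid $K$-space has finite-dimensional de Rham cohomology.
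\end{theo}

\begin{proof}
We may assume that $Y=\Sp A$ is affinoid with global coordinates. Put $D=\D(Y)$. The space $X$ is quasi-compact and separated. Fix a covering of it by $r$ affinoids. For a good $\D_X$-module $\N$ and an $A$-flat $D$-module $G$, put
$$\Phi(\N,G)=\RR\Gamma\bigl(X,\DR(\N\otimes_AG)\bigr).$$
By \ref{good-affinoid} and \ref{tilde}, this is computed by the alternating \v{C}ech complex of the covering. It is thus bounded and lies in degrees $<r$.

For a coherent $\O_X$-module $\FF$ we have
$$\Phi(\D_X\otimes_{\O_X}\FF,G)\simeq\RR\Gamma(X,\omega_X\otimes\FF)\otimes_AG.$$
By Kiehl's finiteness theorem \cite{Ki2}, the $A$-modules $H^j(X,\omega_X\otimes\FF)$ are finite and commute with restriction to affinoid subdomains of $Y$. Finally, each good $\N$ fits in an exact sequence
\begin{equation}\tag{$*$}
0\to\N_1\to\D_X\otimes_{\O_X}\FF\to\N\to0,
\end{equation}
where $\FF\subset\N$ is $\O_X$-coherent, and $\N_1$ is good by \ref{serre}.

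\medskip
{\it Step $1)$: coherence.}
Descending induction on $j$, using $(*)$, shows that $H^j\Phi(\N,D)$ is a finitely generated right $D$-module for every good $\N$.

Let $Y'\subset Y$ be an affinoid subdomain, and let $Z(\N)$ be the cone of
$$\Phi(\N,D)\otimes_D\D(Y')\longrightarrow\RR\Gamma\bigl(h^{-1}Y',\DR(\N\otimes h^*\D_Y)\bigr).$$
It vanishes for $\N=\D_X\otimes\FF$, so $(*)$ gives $Z(\N)\simeq Z(\N_1)[1]$. All these cones lie in degrees $<r$, so iterating gives $Z(\N)=0$.

By \ref{main}, this applies to $\M$. The cohomology sheaves of $h_+\M$ are thus associated with the finitely generated cohomology modules of $C=\Phi(\M,D)$.

\medskip
{\it Step $2)$: modules supported on a fibre.}
Let $y\in Y$, and let $\N$ be a good module vanishing outside $h^{-1}(y)$. In $(*)$, the sheaf $\FF$ is killed by a power of the ideal of $y$. Hence the spaces $H^j(X,\omega_X\otimes\FF)$ have finite dimension. The module $\N_1$ also vanishes outside $h^{-1}(y)$. Descending induction shows that $\RR\Gamma(X,\DR(\N))=\Phi(\N,A)$ has finite-dimensional cohomology.

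\medskip
{\it Step $3)$: the fibres of $C$.}
Let $P^\bullet$ be a finite resolution of $K(y)$ by finite projective $A$-modules, and put $d=\dim Y$. The complex $\check C_y$ from the proof of \ref{criterion} consists of $A$-flat $D$-modules. Its only cohomology is the local cohomology module $H^d_y(A)$, whose socle is $K(y)$. By \ref{kashiwara}.3, this module is $D\otimes_AK(y)$.

There is thus a quasi-isomorphism $D\otimes_AP^\bullet\to\check C_y[d]$ of bounded complexes of $A$-flat $D$-modules. It yields
$$C\otimes^\LL_AK(y)\simeq\Phi(\M,D\otimes_AP^\bullet)\simeq\RR\Gamma\bigl(X,\DR(\M\otimes_A\check C_y)\bigr)[d].$$
The cohomology sheaves of $\M\otimes_A\check C_y$ vanish outside $h^{-1}(y)$. They are holonomic by \ref{recall}.1, hence good by \ref{main}. By Step $2)$, the complex $C\otimes_A^\LL K(y)$ has finite-dimensional cohomology. After changing sides, we conclude by \ref{criterion}.
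\end{proof}

\begin{coro}\label{gaga}
Let $\mathbf X$ be a smooth proper $K$-scheme and $X$ its rigid analytification. Analytification is an equivalence from holonomic $\D_{\mathbf X}$-modules to holonomic $\D_X$-modules.
\end{coro}

\begin{proof}
By rigid GAGA \cite{Ko}, analytification is an equivalence on coherent $\O$-modules. Let $\FF$ be a coherent $\O_{\mathbf X}$-module and $\N$ a coherent $\D_{\mathbf X}$-module. Then $\N$ is a filtered union of coherent $\O_{\mathbf X}$-modules. Since $X$ is quasi-compact, it follows that
$$\Hom_{\D_{\mathbf X}}(\D_{\mathbf X}\otimes\FF,\N)\longrightarrow\Hom_{\D_X}(\D_X\otimes\FF^{\mathrm{an}},\N^{\mathrm{an}})$$
is bijective. Every coherent $\D_{\mathbf X}$-module has a presentation by modules of the form $\D_{\mathbf X}\otimes\FF$. So analytification, which is exact, is fully faithful.

By \ref{main} and \ref{serre}, a holonomic $\D_X$-module is the cokernel of a map $\D_X\otimes\FF_1\to\D_X\otimes\FF_0$ with $\FF_0,\FF_1$ coherent over $\O_X$. These sheaves and this map are algebraic, hence so is the cokernel. Analytification preserves completed local rings at closed points, and therefore the dimension of coherent $\D$-modules.
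\end{proof}

\begin{rema}
Corollary \ref{gaga} does not extend to coherent modules. Take $A=K\langle x\rangle$ and $I=0$ in \ref{counter}, and replace $V$ by the domain $|x|\ge|\pi|$ of the projective line. The same map $\gamma$ defines a locally free $\D$-module of rank two on $\mathbb P^{1,\mathrm{an}}_K$. Its restriction to the unit disc is not good, so it is not algebraic.
\end{rema}

\end{document}
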